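\documentclass[10pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{introthm}{Theorem}

\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\Eq}{\mathrm{Eq}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\It}{\mathrm{It}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Pushdown realizations of nc power series]
{Pushdown Realizations of Non-Commutative Power Series:
equivalence of deterministic pushdown automata is elementary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study identities between non-commutative (nc) formal power series
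that are given by deterministic pushdown realizations.
We prove that every such identity has a certificate of triply
exponential size, which can be checked within the same time bound.
As a corollary, the equivalence problem for deterministic pushdown
automata is decidable in elementary time.
The best bound known before was a tower of exponentials whose height
grows with the size of the automata.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
A realization describes a formal power series in non-commuting (nc)
variables by a finite system that generates all of its coefficients.
One of its main uses is to turn an identity between two series, which
is an infinite family of equations, into a finite statement.
For rational series this goes back to the theory of finite automata
\cite{Sch,BR}: two realizations of dimensions $L_1$ and $L_2$ define
the same series as soon as the coefficients agree on the words of
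length less than $L_1+L_2$.
Porat and Vinnikov \cite{PV1,PV2} developed realization theory for
all nc rational functions.
They showed that two rational expressions are equivalent exactly when
their minimal realizations around a common matrix centre are similar.
The similarity is a finite certificate of the identity, and it remains
valid under substitutions from any stably finite algebra.

This paper asks for certificates of controlled size in the next class
of series, the algebraic ones \cite{CS}.
Here the state space consists of the contents of a stack, it is
infinite, and no useful notion of a minimal realization is available.
We treat the deterministic case, that is, characteristic series of the
languages of deterministic pushdown automata (DPDA).
Whether equality of two such languages is decidable was asked by
Ginsburg and Greibach \cite{GG} in 1966.
The answer took thirty years (for the proofs, see
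\cite{Sen,Sti,Jan12}, and \cite{Jan14} for this form of the bound).

\begin{introthm}[S\'enizergues; Stirling]
\label{thm:known}
Equivalence of DPDA is decidable. It can be decided in time bounded by
a tower of exponentials whose height grows with the size of the input.
\end{introthm}

The only known lower bound is hardness for polynomial time.
Much better upper bounds hold for subclasses, such as simple grammars
\cite{KH,HJM}, automata with a fixed number of turns \cite{Sen03} and
one-counter automata \cite{BGJ}.
On the other hand, bisimilarity, the analogous problem for
nondeterministic pushdown automata, is not elementary \cite{BGKM}, and
for first-order grammars it is Ackermann-complete \cite{Jan14,JS}.
To our knowledge it has remained open whether DPDA equivalence is
\textbf{elementary}, i.e., whether a tower of \textbf{fixed} height
suffices. We show that it is.

\begin{introthm}[Theorem \ref{thm:main}]
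\label{thm:intro}
There is a polynomial $\pi$ such that equivalence of two DPDA of total
size $n$ is decidable in nondeterministic time
\[
2^{2^{2^{\pi(n)}}}.
\]
In particular, the problem is decidable in deterministic quadruply
exponential time.
\end{introthm}

The proof is self-contained.
As in \cite{PV1}, we evaluate a realization on general arguments and
keep track of domains, but no theorem of that paper is used.
Three ingredients have well known ancestors.
The expansions of Subsection \ref{subsec:exp} are a form of the
balancing steps of \cite{Val,Sen,Sti,Jan12}.
Our certificates are sound for the same reason as the self-proving
sets of \cite{KH,Cou}.
The idea of solving an identity for one of finitely many unknown
series, and bounding the number of such eliminations, is taken from
\cite{Sen,Sti,Jan12}.

In Stirling's proof every elimination costs one exponential, because
it rests on a pigeonhole argument over all words of the length reached
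so far.
We organize \textbf{conditional} identities in a finite graph, in
which new stacks are assembled only from pieces of the stacks already
present.
An elimination then costs only a fixed power.
The difficulty is to bound the depth to which stacks are nested in one
another.
We do this by comparing configurations only along \textbf{tame} words,
on which no equivalent configuration can build up its stack.

\underline{The paper is organized as follows.}
Section \ref{sec:prelim} introduces pushdown realizations and
expansions.
In Section \ref{sec:cert} we define certificates and prove that they
are sound (Proposition \ref{prop:sound}).
Section \ref{sec:exist} is the core of the paper: it constructs a
certificate of triply exponential size (Theorem \ref{thm:exist}).
Theorem \ref{thm:intro} is deduced in Section \ref{sec:main}.

\section{Preliminaries}
\label{sec:prelim}
\textbf{Notations:}
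$\Sigma$ is a finite nonempty alphabet and $\emptyset$ is the empty
word. A \textbf{series} is a nc formal power series
$f=\sum_{w\in\Sigma^*}f(w)w$ with coefficients in $\{0,1\}$.
Its left shifts are given by $(\partial_uf)(w)=f(uw)$.
We write $f\equiv_kg$ if $f(w)=g(w)$ whenever $|w|<k$.
Two words are \textbf{comparable} if one is a prefix of the other.
Stacks are words written with the top on the left, and a suffix of a
stack (possibly empty, possibly the whole stack) is called a
\textbf{base} of it.

\subsection{Pushdown realizations}
\begin{definition}
A \textbf{pushdown realization} $\cR$ consists of a finite set $Q$ of
states, a finite stack alphabet $\Gamma$, an integer $\ell\ge2$ and
the following data for every \textbf{mode} $B=pA$, where $p\in Q$ and
$A\in\Gamma$. Either
\begin{enumerate}
\item[1.] $B$ is \textbf{unstable} and has a single rule $pA\to q$
with $q\in Q$; or
\item[2.] $B$ is \textbf{stable}, has an output $o(B)\in\{0,1\}$, and
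has for every $x\in\Sigma$ exactly one rule
$pA\xrightarrow{x}q\gamma$, with $q\in Q$, $\gamma\in\Gamma^*$ and
$|\gamma|\le\ell$.
\end{enumerate}
We denote by $|\cR|$ the length of its description, with $\ell$
written in unary.
\end{definition}

The \textbf{run} from a state $p$ and a stack $\sigma$ on a word $w$
applies unstable rules as long as possible, reads a letter by the rule
of the top mode, and repeats. It stops when the stack is empty, or
when the top mode is stable and no letter is left.

A \textbf{tail} is a tuple of series $T=(t_q)_{q\in Q}$.
For a stack $\sigma$ we define a tail $\sigma T$, with components
$p\sigma T$, as follows.
If the run from $p\sigma$ on $w$ empties the stack in the state $q$
with the suffix $w'$ unread, then $(p\sigma T)(w)=t_q(w')$.
Otherwise $(p\sigma T)(w)$ is the output of the top mode at the end of
the run. Clearly $(\sigma\sigma')T=\sigma(\sigma'T)$, and
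\begin{equation}
\label{eq:nonexp}
T\equiv_kT'\ \text{ componentwise}\quad\Longrightarrow\quad
p\sigma T\equiv_kp\sigma T'.
\end{equation}

A word \textbf{erases} the mode $B=pA$ if the run from $pA$ on this
word empties the stack. If it does so in the state $q$, then $q$ is an
\textbf{exit} of $B$. For every exit we fix a shortest such word
$v(B,q)$; it is empty if $B$ is unstable. Thus
\begin{equation}
\label{eq:exit}
\partial_{v(B,q)}(BT)=t_q,
\end{equation}
and $BT$ depends only on the components $t_q$ indexed by exits.
In the derivation tree of $v(B,q)$ no pair (mode, exit) is repeated on
a branch. Hence all these words have length at most
$M:=\ell^{|Q|^2|\Gamma|}$.

\subsection{Expansions}
\label{subsec:exp}
Let $B$ be a stable mode. A series $f$ \textbf{expands along} $B$ if
$f=BT$ for some tail $T$. By (\ref{eq:exit}) this is equivalent to
$f=\Phi_Bf$, where
\[
\Phi_Bf:=BU,\qquad
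U_q=\begin{cases}\partial_{v(B,q)}f&\text{if $q$ is an exit of $B$},\\
0&\text{otherwise}.\end{cases}
\]

Let $B\xrightarrow{x}q_0A_1\cdots A_j$ be a rule and let
$0\le i\le j$. A \textbf{route} of $B$ is a word $z=xv_1\cdots v_i$,
given together with states $q_1,\ldots,q_i$, such that $q_h$ is an
exit of $q_{h-1}A_h$ and $v_h=v(q_{h-1}A_h,q_h)$ for $1\le h\le i$.
If $i=j$, then $q_j$ is an exit of $B$, and we say that the route
\textbf{ends in} $q_j$.
If $i<j$ and $B'=q_iA_{i+1}$ is stable, we say that it
\textbf{leads to} $B'$.
The \textbf{route conditions} on a series $f$ are
\begin{equation}
\label{eq:route}
\begin{aligned}
\partial_zf&=\partial_{v(B,q)}f
&&\text{for the routes $z$ that end in $q$},\\
\partial_zf&=\Phi_{B'}\partial_zf
&&\text{for the routes $z$ that lead to $B'$}.
\end{aligned}
\end{equation}

\begin{lemma}
\label{lem:exp}
Let $B$ be a stable mode and let $f,g$ be series.
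\begin{enumerate}
\item[1.] If $f$ expands along $B$, then $f(\emptyset)=o(B)$ and the
route conditions hold.
\item[2.] If $f(\emptyset)=o(B)$ and the route conditions hold with
$\equiv_k$ in place of equality, then $f\equiv_{k+1}\Phi_Bf$.
\item[3.] Let $f\equiv_{k+1}\Phi_Bf$, $g\equiv_{k+1}\Phi_Bg$ and
$|w|\le k$. Suppose that $f$ and $g$ agree on all words shorter than
$w$, and that $w$ is comparable with a word $y\in\Sigma^M$ which does
not erase $B$. Then $f(w)=g(w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. If $f=BT$, then $\partial_zf=q_iA_{i+1}\cdots A_jT$ for a route $z$
as above. Both conditions follow, the first one by (\ref{eq:exit}).

2. Write $\Phi_Bf=BU$. We show by descending induction on $i$ that
\[
\partial_zf\equiv_kq_iA_{i+1}\cdots A_jU
\]
for every route $z=xv_1\cdots v_i$.
For $i=j$ this is the first route condition.
If $q_iA_{i+1}$ is unstable, it is the statement for $i+1$.
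If $B'=q_iA_{i+1}$ is stable, then
$\partial_zf\equiv_k\Phi_{B'}\partial_zf$, and for every exit $q$ of
$B'$ we have
$\partial_{zv(B',q)}f\equiv_kqA_{i+2}\cdots A_jU$ by induction; now
apply (\ref{eq:nonexp}).
The case $i=0$ gives $\partial_xf\equiv_k\partial_x(BU)$ for every
letter $x$.

3. If $w$ does not erase $B$, then $(BT)(w)$ does not depend on $T$,
so $f(w)=g(w)$. Otherwise $w=uw'$, where the stack becomes empty after
$u$, in some state $q$. The word $u$ is not a prefix of $y$, so
$|u|>M\ge|v(B,q)|$. Therefore
$f(w)=f(v(B,q)w')=g(v(B,q)w')=g(w)$.
\end{proof}

\subsection{Positions and substitutions}
Let $W$ be the set of all suffixes of all routes and of all the words
$v(B,q)$, including $\emptyset$. Its words have length at most
$\ell M+1$. We put
\[
S=Q\times W,\qquad m=|S|,\qquad
K_0=\ell(\ell M+1),\qquad K=K_0+\ell M.
\]
A mode has at most $|\Sigma|(\ell+1)|Q|^\ell$ routes, so $m$ and $K$
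are at most exponential in a polynomial of $|\cR|$.

The elements of $S$ are called \textbf{variables}.
A \textbf{position} is either a variable or a \textbf{stable
position} $p\sigma$, where $\sigma\ne\emptyset$ and the top mode is
stable. The output of a stable position is that of its top mode.
The value $P(T)$ of a position on a tail is $\partial_vt_q$ if
$P=(q,v)$, and $p\sigma T$ if $P=p\sigma$.

A position $P$ can be placed on top of a stack $\sigma$.
If $P=p\rho$ is stable, then $P\sigma:=p\rho\sigma$.
If $P=(q,v)$, we run from $q\sigma$ on $v$. Then $P\sigma$ is the
variable $(q',v')$ if the stack is emptied in the state $q'$ with $v'$
unread, and otherwise it is the stable position at the end of the run.
We have
\[
(P\sigma)(T)=P(\sigma T),\qquad(P\sigma)\sigma'=P(\sigma\sigma').
\]
For a stable position and $z\in W$ we put
$\partial_z(p\sigma):=(p,z)\sigma$; its value on $T$ is
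$\partial_z(p\sigma T)$. Note that $W$ contains every letter.
Each letter puts at most $\ell$ symbols on the stack, hence
\begin{equation}
\label{eq:cap}
\text{for $s\in S$, $s\sigma$ is a variable or equals $p\kappa\sigma'$,
with $|\kappa|\le K_0$ and $\sigma'$ a base of $\sigma$.}
\end{equation}

A \textbf{substitution} is a partial map $\varphi$ from $S$ to
positions which has no cycle among the variables.
The \textbf{run of $P$ on $u$ modulo $\varphi$} repeats the following
two moves. A variable $s\in\dom\varphi$ is replaced by $\varphi(s)$.
A stable position $P'$ reads the next letter $x$ of $u$ and becomes
$\partial_xP'$.
The \textbf{outcome} of the run is $(s,u')$ if it arrives at a
variable $s\notin\dom\varphi$ with the suffix $u'$ unread.
The outcome is $\infty$ if the run is at a stable position after
reading all of $u$.

\section{Certificates}
\label{sec:cert}
A certificate is a graph. Every path from its root describes a stack,
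and every node lists identities which are asserted for the stacks that
lead to it.

\begin{definition}
\label{def:cert}
A \textbf{certificate} for $\cR$ is a finite directed graph with a
root, whose edges $\nu\xrightarrow{\sigma}\tau$ are labelled by
stacks. Every node $\nu$ carries a substitution $\varphi_\nu$ and
three finite sets: a set $\Eq_\nu$ of \textbf{equations} $(P,P')$, a
set $\Cl_\nu$ of \textbf{claims} $(P,B)$ and a set $\It_\nu$ of
\textbf{items} $(P,P',y)$. Here $P,P'$ are positions, $B$ is a stable
mode and $y\in\Sigma^M$.

A claim $(P,B)\in\Cl_\nu$ is \textbf{unfolded} if $P$ is stable with
output $o(B)$, if $(\partial_zP,\partial_{v(B,q)}P)\in\Eq_\nu$ for
every route $z$ of $B$ that ends in $q$, and if
$(\partial_zP,B')\in\Cl_\nu$ for every route $z$ of $B$ that leads to
$B'$. The following conditions are required.
\begin{enumerate}
\item[(C1)] At the root the substitution is empty and there is no
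claim $(s,B)$ with $s\in S$.
\item[(C2)] Let $\nu\xrightarrow{\sigma}\tau$ be an edge and $s\in S$.
If $s\in\dom\varphi_\tau$, then
$(s\sigma,\varphi_\tau(s)\sigma)\in\Eq_\nu$.
If $(s,B)\in\Cl_\tau$, then $(s\sigma,B)\in\Cl_\nu$.
\item[(C3)] If $(P,B)\in\Cl_\nu$ and $P$ is stable, then there are
edges $\nu\xrightarrow{\sigma}\tau\xrightarrow{\sigma'}\tau'$ and an
unfolded claim $(P',B)\in\Cl_{\tau'}$ with $P=P'\sigma'\sigma$.
\item[(C4)] If $(P,P')\in\Eq_\nu$, then $(P,P',y)\in\It_\nu$ for all
$y\in\Sigma^M$. Every item $(P,P',y)\in\It_\nu$ satisfies one of the
following:
\begin{enumerate}
\item[(a)] $(P,B),(P',B)\in\Cl_\nu$ for some $B$ that is not erased
by $y$;
\item[(b)] $P=P'$;
\item[(c)] one of $P,P'$ is a variable $s\in\dom\varphi_\nu$, and
replacing it by $\varphi_\nu(s)$ gives an item of $\It_\nu$;
\item[(d)] $P,P'$ are stable with the same output and, writing $y=xy'$
with $x\in\Sigma$, we have
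$(\partial_xP,\partial_xP',y'x')\in\It_\nu$ for all $x'\in\Sigma$.
\end{enumerate}
\end{enumerate}
\end{definition}

The word $y$ in an item is a window that shows the next $M$ letters of
the input.

\begin{proposition}[Soundness]
\label{prop:sound}
If $(P,P')$ is an equation at the root of a certificate, then
$P(T)=P'(T)$ for every tail $T$.
\end{proposition}
\begin{proof}
Fix $T$. To every path from the root we attach a tail: the empty path
gets $T$, and appending an edge labelled $\sigma$ changes $U$ into
$\sigma U$. We prove by induction on $k$ that, for every path with end
$\nu$ and tail $U$,
\begin{enumerate}
\item[(i)] $P(U)\equiv_k\Phi_B(P(U))$ for $(P,B)\in\Cl_\nu$;
\item[(ii)] $s(U)\equiv_k\varphi_\nu(s)(U)$ for
$s\in\dom\varphi_\nu$;
\item[(iii)] $P(U)\equiv_kP'(U)$ for $(P,P')\in\Eq_\nu$.
\end{enumerate}
For $k=0$ there is nothing to prove. Assume the three statements for
$k$ and for all paths.

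$\bullet$ By Lemma \ref{lem:exp}(2), statement (i) holds with $k+1$
for the unfolded claims, on all paths. Extending a path by the two
edges in (C3), we obtain it for all claims with a stable position.

$\bullet$ The remaining statements for $k+1$ are proved by induction
on the length of the path. Statement (ii), and statement (i) for
variables, are void for the empty path by (C1). For a longer path they
follow by (C2) from (iii) and (i) for the path without its last edge.

$\bullet$ For (iii) we show the following.
\emph{Let $(P,P',y)\in\It_\nu$, and let $w$ be comparable with $y$,
$|w|\le k$. If $P(U)$ and $P'(U)$ agree on all words shorter than $w$,
then they agree on $w$.}
We use induction on $|w|$, and for fixed $|w|$ on the number of
replacements (c) that are still possible; this number is finite since
$\varphi_\nu$ has no cycle.
Case (a) is Lemma \ref{lem:exp}(3), and case (b) is trivial.
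In case (c) the replacement does not change the coefficients of words
of length at most $k$, by (ii).
In case (d) the outputs agree if $w=\emptyset$. Otherwise $w=xw'$, and
we pass to $(\partial_xP,\partial_xP',y'x')$ with $x'$ chosen so that
$y'x'$ is comparable with $w'$.

An equation gives items for all windows $y$, so (iii) for $k$ now
implies (iii) for $k+1$.
\end{proof}

\section{Existence of Small Certificates}
\label{sec:exist}
We build a certificate in stages. Every node $\nu$ has a nonempty set
of tails $\cD_\nu$ as its \textbf{domain}.
An equation $(P,P')$ is \textbf{valid} at $\nu$ if $P(T)=P'(T)$ for
all $T\in\cD_\nu$. A claim $(P,B)$ is valid at $\nu$ if $P(T)$ expands
along $B$ for all $T\in\cD_\nu$.
The construction refers to validity freely. It is an existence proof,
and no algorithm has to carry it out.

\subsection{Frames and nodes}
At every stage we have a finite set of \textbf{frames}.
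A frame $\lambda$ has a stack, also denoted by $\lambda$, and a set of
tails $\cD_\lambda$. It remembers how it was made, so different frames
may have the same stack. Each frame $\lambda$ is created together with
its \textbf{nodes}: for every stack $\kappa$ with $|\kappa|\le K$,
state $p$ and stable mode $B$, there is a node
$\nu=(\lambda;\kappa,p,B)$ with
\[
\lambda_\nu:=\lambda,\qquad
\cD_\nu:=\{T\in\cD_\lambda:\ p\kappa\lambda T
\text{ expands along }B\},
\]
provided that this set is nonempty. There is one more node, the
\textbf{root}. Its frame is the empty primitive frame defined below,
and its domain consists of all tails.
Nodes are ordered by the time of their creation, with ties broken
arbitrarily.

There are three kinds of frames.
\begin{enumerate}
\item[1.] The \textbf{primitive} frames are the stacks of length at
most $K$, with all tails as the domain. Initially these are the only
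frames.
\item[2.] A \textbf{capped} frame is made from a frame $\lambda$, a
variable $s$, a stable position $p\kappa\lambda$ with
$0<|\kappa|\le K$, and a nonempty base $\kappa'$ of $\kappa$.
Its stack is $\kappa'\lambda$ and its domain is
$\{T\in\cD_\lambda:\ s(T)=p\kappa\lambda T\}$.
\item[3.] A \textbf{composite} frame $(\rho,\nu)$ is made from a
nonempty frame $\rho$ and a node $\nu$ with
$\lambda_\nu\cD_\nu\subseteq\cD_\rho$.
Its stack is $\rho\lambda_\nu$ and its domain is $\cD_\nu$.
\end{enumerate}
Frames will be added in such a way that
\begin{equation}
\label{eq:bases}
\text{every base of a frame $\lambda$ is the stack of a frame whose
domain contains $\cD_\lambda$.}
\end{equation}
The \textbf{edges} of the graph are
\[
\nu\xrightarrow{\emptyset}\tau\ \text{ if }\
\cD_\nu\subseteq\cD_\tau,\qquad\quad
\nu\xrightarrow{\lambda_\nu}\tau\ \text{ if }\
\lambda_\nu\cD_\nu\subseteq\cD_\tau.
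\]

A \textbf{low site} of a node $\nu$ is the stack of a frame $\lambda$
with $\cD_\nu\subseteq\cD_\lambda$; an example is $\lambda_\nu$.
A \textbf{high site} of $\nu$ is a stack $\rho\lambda_\nu$, where
$\rho$ is a frame with $\lambda_\nu\cD_\nu\subseteq\cD_\rho$.
By (\ref{eq:bases}), a base of a site is a site and a base of a low
site is a low site.
A position has \textbf{cap at most $h$} at $\nu$ if it is a variable,
or if it equals $p\kappa\sigma$ with $\sigma$ a site and
$|\kappa|\le h$.
It is \textbf{low with cap at most $h$} if it is a variable, or if
$\sigma$ can moreover be chosen low.
The word \textbf{low} alone means low with cap at most $K$.

Every node carries a substitution $\varphi_\nu$, initially empty, such
that
\begin{equation}
\label{eq:subst}
(s,\varphi_\nu(s))\text{ is valid at $\nu$ and $\varphi_\nu(s)$ is low
with cap $0$, for all }s\in\dom\varphi_\nu.
\end{equation}
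At some stage a node may also receive one \textbf{extra equation},
which is valid and whose sides have cap at most $K_0$.
Frames, values of substitutions and extra equations are never removed
or changed.

The remaining data are derived from these at every stage.
The set $\Cl_\nu$ consists of all valid claims whose position has cap
at most $K$. The set $\Eq_\nu$ consists of
\begin{enumerate}
\item[(E1)] all valid equations whose sides are low with cap at most
$K_0$;
\item[(E2)] the equations $(s\lambda_\nu,\varphi_\tau(s)\lambda_\nu)$,
for the edges $\nu\xrightarrow{\lambda_\nu}\tau$ and
$s\in\dom\varphi_\tau$;
\item[(E3)] the extra equation of $\nu$, if there is one.
\end{enumerate}
By (\ref{eq:cap}) and (\ref{eq:subst}), all of these are valid and
their sides have cap at most $K_0$.
For an edge $\nu\xrightarrow{\emptyset}\tau$, the equations
$(s,\varphi_\tau(s))$ belong to (E1) at $\nu$.

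The set $\It_\nu$ is generated from the items $(P,P',y)$ with
$(P,P')\in\Eq_\nu$ and $y\in\Sigma^M$. To a generated item $(P,P',y)$
we apply the first of the following cases that fits.
\begin{enumerate}
\item[(a)] Some claim $(P,B)$ is valid at $\nu$ and $y$ does not erase
$B$. The item is called \textbf{settled} and has no successor.
\item[(b)] $P=P'$. The item has no successor.
\item[(c)] One side is in $\dom\varphi_\nu$. The successor is obtained
by replacing the first such side, as in (C4)(c).
\item[(d)] Both sides are stable. The successors are those listed in
(C4)(d).
\item[(e)] Otherwise the item is called \textbf{stuck}.
\end{enumerate}
The two sides of a generated item form a valid equation.
In a stuck item, one side is a variable outside $\dom\varphi_\nu$, and
the other side is stable or is a different variable outside
$\dom\varphi_\nu$.
We call a stuck item \textbf{low} if both of its sides are low.

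\begin{lemma}
\label{lem:caps}
Follow one side along a chain of generated items, starting from an
equation or from a replacement, where it equals $P_0$.
Until it becomes a variable, its stack consists of at most $\ell M$
symbols on top of a base of the stack of $P_0$.
Consequently, both sides of every generated item have cap at most $K$.
Moreover, a side remains low for the rest of the chain if it starts
low with cap at most $K_0$, or once it has been a variable.
\end{lemma}
\begin{proof}
A stable position expands along its own top mode $B$, and hence so
does the other side of the item. An item from which a letter is read
is not settled, so its window erases $B$.
Thus every symbol of the stack of $P_0$, once it is on top, is erased
within $M$ letters. In the meantime at most $\ell M$ symbols are put
on the stack.
The other statements follow, as $P_0$ has cap at most $K_0$ and every
replacement is low with cap $0$.
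\end{proof}

\begin{lemma}
\label{lem:closed}
If no node has a stuck item, then the above data form a certificate.
\end{lemma}
\begin{proof}
$\bullet$ As $T$ ranges over all tails, the constant coefficients of
the values of distinct variables vary independently, while the
constant coefficient of a stable position is fixed.
Hence no claim $(s,B)$, and no equation $(s,P)$ with $P\ne s$, is
valid at the root. This gives (C1).

$\bullet$ Condition (C2) holds by the definitions and (\ref{eq:cap}).

$\bullet$ Let $(P,B)\in\Cl_\nu$ with $P$ stable. Write
$P=p\kappa\sigma$ with $\sigma$ a site and $0<|\kappa|\le K$, moving
the top symbol of the site into $\kappa$ if necessary.
Either $\sigma=\rho$ is a low site, or $\sigma=\rho\lambda_\nu$ is a
high site, for a frame $\rho$ as in the definition of sites.
Put $\tau=(\rho;\kappa,p,B)$ and $\tau'=(\kappa;\emptyset,p,B)$, where
in $\tau'$ we regard $\kappa$ as a primitive frame.
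Since the claim is valid, these nodes exist, there is an edge from
$\nu$ to $\tau$ labelled $\emptyset$ or $\lambda_\nu$ respectively,
and there is an edge $\tau\xrightarrow{\rho}\tau'$.
The claim $(p\kappa,B)$ is valid at $\tau'$. It is unfolded by Lemma
\ref{lem:exp}(1) and (\ref{eq:cap}). This gives (C3).

$\bullet$ For a settled item the claims $(P,B)$ and $(P',B)$ are both
valid, so they are in $\Cl_\nu$ by Lemma \ref{lem:caps}.
In case (d) the outputs agree because $\cD_\nu\ne\emptyset$.
This gives (C4). All the sets are finite by Lemma \ref{lem:caps}.
\end{proof}

\subsection{Tame words}
We write $\out_\nu(P,u)$ for the outcome of the run of $P$ on $u$
modulo $\varphi_\nu$.

\begin{definition}
Let $\cD$ be a set of tails, $P$ a position, $u\in\Sigma^*$ and
$y\in\Sigma^M$. The pair $(u,y)$ is \textbf{tame for $P$ on $\cD$} if
the following holds for every factorization $u=u'u''$ and every stable
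mode $B$: if $\partial_{u'}(P(T))$ expands along $B$ for all
$T\in\cD$, then the first $M$ letters of $u''y$ erase $B$.
\end{definition}

Two properties are immediate from the definition.
\begin{enumerate}
\item[(T1)] Let $(u'u'',y)$ be tame for $P$ on $\cD$, and let
$P'(T)=\partial_{u'}(P(T))$ for all $T\in\cD$. Then $(u'',y)$ is tame
for $P'$ on $\cD$.
\item[(T2)] If $\sigma\cD\subseteq\cD'$ and $(u,y)$ is tame for
$P\sigma$ on $\cD$, then it is tame for $P$ on $\cD'$.
\end{enumerate}
The point is that tameness depends on the values of a position, and
not on the stack that represents them.

\begin{lemma}
\label{lem:tame}
Let $(P,P')\in\Eq_\nu$.
\begin{enumerate}
\item[1.] If a stuck item with window $y$ is generated from $(P,P')$
by reading $u$, then $(u,y)$ is tame for $P$ on $\cD_\nu$.
\item[2.] If $(P,P')$ generates no stuck item and $(u,y)$ is tame for
$P$ on $\cD_\nu$, then $\out_\nu(P,u)=\out_\nu(P',u)$.
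\end{enumerate}
\end{lemma}
\begin{proof}
Follow the chain of items that reads $u$ and takes its windows from
$uy$. Its two sides perform the runs of $P$ and $P'$ modulo
$\varphi_\nu$. After a prefix $u'$ has been read, both have the value
$\partial_{u'}(P(T))$ for $T\in\cD_\nu$.
In part 1 no item of the chain is settled, and this is tameness.
In part 2 no item is settled or stuck. So either the two sides become
identical, or both are stable after $u$ has been read. In both cases
the outcomes agree.
\end{proof}

\subsection{The rank of a frame}
Every frame $\lambda$ will be equipped with a base $\theta_\lambda$ of
its stack and with a set of \textbf{relations} $s\mapsto H$.
Their left sides are \textbf{distinct} variables and their right sides
are stable positions.
The number of relations is the \textbf{rank} $\rk\lambda$, so that
\begin{equation}
\label{eq:rank}
\rk\lambda\le m.
\end{equation}
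Every relation $s\mapsto H$ has an \textbf{origin}. This is a sequence
of nodes $\tau_0,\ldots,\tau_j$, all created before $\lambda$, with
edges $\tau_i\xrightarrow{\lambda_{\tau_i}}\tau_{i+1}$, such that
\begin{equation}
\label{eq:origin}
\cD_\lambda\subseteq\cD_{\tau_0},\qquad
\theta_\lambda=\theta'\lambda_{\tau_{j-1}}\cdots\lambda_{\tau_0},
\qquad
(s\theta',H\theta')\text{ is the extra equation of }\tau_j,
\end{equation}
for some stack $\theta'$.
In particular $s\theta_\lambda$ and $H\theta_\lambda$ have the same
values on $\cD_\lambda$.

We call a node $\nu$ \textbf{ready} if no older node has a stuck item
and $\nu$ has no low stuck item.
The next lemma says that, at a ready node, the relations are respected
by the runs on tame words.

\begin{lemma}
\label{lem:transfer}
Let $\nu$ be ready, let $s\mapsto H$ be a relation of $\lambda_\nu$
and put $\theta=\theta_{\lambda_\nu}$. If $(u,y)$ is tame for
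$s\theta$ on $\cD_\nu$, then
$\out_\nu(s\theta,u)=\out_\nu(H\theta,u)$.
\end{lemma}
\begin{proof}
Let $\tau_0,\ldots,\tau_j$ be the origin of the relation. These nodes
are older than $\nu$, so they have no stuck items.
Put $\sigma_0=\emptyset$ and $\sigma_{i+1}=\lambda_{\tau_i}\sigma_i$;
then $\sigma_i\cD_\nu\subseteq\cD_{\tau_i}$.
Call a pair of positions $(P,P')$ \emph{$i$-good} if
\[
\out_\nu(P\sigma_i,u)=\out_\nu(P'\sigma_i,u)
\]
for all $(u,y)$ that are tame for $P\sigma_i$ on $\cD_\nu$.
Consider the statements
\begin{enumerate}
\item[$(A_i)$] $(r,\varphi_{\tau_i}(r))$ is $i$-good for every
$r\in\dom\varphi_{\tau_i}$;
\item[$(B_i)$] every equation in $\Eq_{\tau_i}$ is $i$-good.
\end{enumerate}
By (\ref{eq:origin}) the lemma follows from $(B_j)$.

$\bullet$ $(A_0)$ holds. Indeed, there is an edge
$\nu\xrightarrow{\emptyset}\tau_0$, so the pairs in question belong to
(E1) at $\nu$. By Lemma \ref{lem:caps} any stuck item that they
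generate is low, so there is none. Apply Lemma \ref{lem:tame}(2).

$\bullet$ $(B_i)$ implies $(A_{i+1})$, because
$(r\lambda_{\tau_i},\varphi_{\tau_{i+1}}(r)\lambda_{\tau_i})$ belongs
to (E2) at $\tau_i$.

$\bullet$ $(A_i)$ implies $(B_i)$. Let $(P,P')\in\Eq_{\tau_i}$ and let
$(u,y)$ be tame for $P\sigma_i$ on $\cD_\nu$.
Follow the run of $P$ on $u$ modulo $\varphi_{\tau_i}$, and denote by
$R$ its current position and by $u''$ the unread suffix.
By (\ref{eq:subst}) and (T1), the pair $(u'',y)$ is always tame for
$R\sigma_i$ on $\cD_\nu$.
The outcome $\out_\nu(R\sigma_i,u'')$ does not change when a letter is
read, and by $(A_i)$ it does not change when a variable is replaced.
Therefore
\[
\out_\nu(P\sigma_i,u)=
\begin{cases}
\infty&\text{if }\out_{\tau_i}(P,u)=\infty,\\
\out_\nu(r\sigma_i,u'')&\text{if }\out_{\tau_i}(P,u)=(r,u'').
\end{cases}
\]
The same formula holds for $P'$, since $(u,y)$ is also tame for
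$P'\sigma_i$.
Finally $\out_{\tau_i}(P,u)=\out_{\tau_i}(P',u)$, by (T2) and Lemma
\ref{lem:tame}(2).
\end{proof}

\begin{lemma}[A new relation]
\label{lem:new}
Let $\nu$ be a ready node which has a stuck item and has no extra
equation yet, and put $\theta=\theta_{\lambda_\nu}$.
Then there are a variable $s$, which is not the left side of a
relation of $\lambda_\nu$, and a stable position $H$, such that
$(s\theta,H\theta)$ is valid at $\nu$ and its sides have cap at most
$K_0$.
\end{lemma}
\begin{proof}
The stuck item is not low. By Lemma \ref{lem:caps} it is generated
from an equation $(r\lambda_\nu,R\lambda_\nu)$ of type (E2), say by
reading $u$ and with final window $y$.
The first side stays low. Hence $R$ is stable and its run on $u$ does
not empty its stack, for otherwise the second side would become low
too.
So the first side of the stuck item is a variable
$s^*\notin\dom\varphi_\nu$, i.e.,
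\[
\out_\nu(r\lambda_\nu,u)=(s^*,\emptyset).
\]
By Lemma \ref{lem:tame}(1), the pair $(u,y)$ is tame for
$r\lambda_\nu$ on $\cD_\nu$.

We construct variables $s_i$ and factorizations $u=u_i'u_i''$ such
that
\begin{equation}
\label{eq:thread}
\out_\nu(s_i\theta,u_i'')=(s^*,\emptyset)\quad\text{and}\quad
(s_i\theta)(T)=\partial_{u_i'}\big((r\lambda_\nu)(T)\big)
\ \text{ for }T\in\cD_\nu.
\end{equation}
Write $\lambda_\nu=\eta\theta$. The run of $r\eta$ on $u$, without any
substitution, must arrive at a variable, since otherwise
$\out_\nu(r\lambda_\nu,u)=\infty$.
Let $s_0$ be this variable and $u_0''$ the unread suffix. Then
(\ref{eq:thread}) holds for $i=0$.

Suppose that $\lambda_\nu$ has a relation $s_i\mapsto H_i$.
By (T1) and Lemma \ref{lem:transfer},
$\out_\nu(H_i\theta,u_i'')=(s^*,\emptyset)$.
Hence the run of $H_i$ on $u_i''$, without any substitution, arrives
at a variable $s_{i+1}$ with some suffix $u_{i+1}''$ unread.
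The relation is valid on $\cD_\nu\subseteq\cD_{\lambda_\nu}$, so
(\ref{eq:thread}) holds for $i+1$.
As $H_i$ is stable, $u_{i+1}''$ is shorter than $u_i''$.

The process therefore stops, at a variable $s=s_k$ which is not the
left side of a relation. Let $R'$ be the stable position reached from
$R$ by reading $u_k'$, and put $H=R'\eta$.
For $T\in\cD_\nu$ we have
\[
(H\theta)(T)=\partial_{u_k'}\big((R\lambda_\nu)(T)\big)
=\partial_{u_k'}\big((r\lambda_\nu)(T)\big)=(s\theta)(T).
\]
The position $s\theta$ has cap at most $K_0$ by (\ref{eq:cap}).
The position $H\theta=R'\lambda_\nu$ has cap at most $\ell M\le K_0$
by Lemma \ref{lem:caps}, since $R\lambda_\nu$ has cap $0$.
\end{proof}

\subsection{The construction}
\label{subsec:constr}
A primitive frame has $\theta_\lambda=\emptyset$ and no relations.
As long as there is a stuck item, we perform the following
\textbf{stage}.

Let $\nu$ be the oldest node that has a stuck item. Choose one of its
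stuck items, a low one if possible.
Denote its sides by $s$ and $P$, where $s\notin\dom\varphi_\nu$ is a
variable.

\textbf{\underline{Step 1.}}
This step is performed only if the item is not low. Then $\nu$ is
ready, and by Lemma \ref{lem:caps} we have $P=p\kappa\rho\lambda_\nu$,
where $|\kappa|\le K$ and $\rho$ is a nonempty frame with
$\lambda_\nu\cD_\nu\subseteq\cD_\rho$.

If $\nu$ has no extra equation, we give it the one provided by Lemma
\ref{lem:new}. In either case its extra equation now has the form
$(s_\nu\theta,H_\nu\theta)$, where $\theta=\theta_{\lambda_\nu}$ and
$s_\nu$ is not the left side of a relation of $\lambda_\nu$.

For every nonempty base of $\rho$ we choose, by (\ref{eq:bases}), a
frame $\rho'$ with this stack and with $\cD_{\rho'}\supseteq\cD_\rho$.
We create the composite frame $\mu=(\rho',\nu)$ and equip it as
follows.
\begin{enumerate}
\item[$\bullet$] If $\rk\rho'>\rk\lambda_\nu$, then
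$\theta_\mu=\theta_{\rho'}\lambda_\nu$ and $\mu$ has the relations of
$\rho'$. The node $\nu$ is put in front of each origin. The edge that
this requires exists, since
$\lambda_\nu\cD_\nu\subseteq\cD_{\rho'}\subseteq\cD_{\tau_0}$.
\item[$\bullet$] Otherwise $\theta_\mu=\theta$, and $\mu$ has the
relations of $\lambda_\nu$, with their origins, together with
$s_\nu\mapsto H_\nu$, whose origin is the single node $\nu$.
\end{enumerate}
In both cases (\ref{eq:origin}) holds, the left sides are distinct,
and
\begin{equation}
\label{eq:rkmu}
\rk(\rho',\nu)=\max\{\rk\rho',\ \rk\lambda_\nu+1\}.
\end{equation}
After this step $\rho\lambda_\nu$ is a low site of $\nu$, so $P$ is
low.

\textbf{\underline{Step 2.}}
We extend $\varphi_\nu$ to $s$.
If $P$ is a variable, we put $\varphi_\nu(s)=P$. This creates no
cycle, as $P\ne s$ and $P\notin\dom\varphi_\nu$.

Let $P$ be stable. If there is a stable position $P'$, low with cap
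$0$, such that $(s,P')$ is valid at $\nu$, we put
$\varphi_\nu(s)=P'$.
Otherwise $P=p\kappa\lambda$, where $0<|\kappa|\le K$ and $\lambda$ is
a frame with $\cD_\nu\subseteq\cD_\lambda$.
We create the capped frames made from $\lambda$, $s$, $P$ and all the
nonempty bases $\kappa'$ of $\kappa$. They inherit $\theta_\lambda$
and the relations of $\lambda$.
Their domain contains $\cD_\nu$, so $P$ is now low with cap $0$, and
we put $\varphi_\nu(s)=P$.

This completes the stage. It preserves (\ref{eq:bases}) and
(\ref{eq:subst}). Since it enlarges $\dom\varphi_\nu$, every node is
chosen in at most $m$ stages.

\subsection{The size of the certificate}
Let $c\ge\max\{2,m,K\}$ be an integer which bounds the number of
primitive frames and the number of nodes of any one frame, and which
is larger than the number of tuples $(s,p,\kappa,\kappa')$ that can
occur in a capped frame. We can choose $c$ so that $\log c$ is at most
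exponential in a polynomial of $|\cR|$.

\begin{lemma}
\label{lem:cappings}
Suppose that each frame in a sequence is a capped frame made from the
preceding one. Then the variables used in these cappings are distinct,
so there are at most $m$ of them.
Moreover, the same capped frame is never created twice.
\end{lemma}
\begin{proof}
Suppose that Step 2, at the node $\nu$, caps the frame $\lambda$ using
the variable $s$. Assume that $\lambda$ arose by successive cappings,
one of which used $\lambda_1$, $s$ and $p_1\kappa_1\lambda_1$.
That capping also created a frame with the stack $\kappa_1\lambda_1$,
whose domain contains $\cD_\lambda\supseteq\cD_\nu$.
Thus $p_1\kappa_1\lambda_1$ is low with cap $0$ at $\nu$, and
$(s,p_1\kappa_1\lambda_1)$ is valid there. In that case Step 2 creates
no frame, a contradiction.
Likewise, if the frames made from $\lambda$, $s$ and $P$ already
exist, then $P$ itself is low with cap $0$ and no frame is created.
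\end{proof}

\begin{lemma}
\label{lem:count}
Put $Z_k=c^{\,m\cdot12^{k+1}}$. At every stage and for every $k\ge0$,
there are at most $Z_k$ frames of rank at most $k$, and their stacks
have length at most $Z_k$.
\end{lemma}
\begin{proof}
The statement is void for $k=-1$, where $Z_{-1}=c^m$.
Assume it for $k-1$ and put $Z=Z_{k-1}$, so that $Z\ge c^m\ge c$.

$\bullet$ By (\ref{eq:rkmu}), a composite frame of rank at most $k$ is
created at a node $\nu$ with $\rk\lambda_\nu\le k-1$.
There are at most $cZ$ such nodes, and each is chosen at most $m$
times. So all these frames are created in at most $mcZ\le Z^3$ stages.

$\bullet$ Start from a frame of rank at most $k$. Pass repeatedly from
a capped frame to the frame from which it was made, and from a
composite frame $(\rho,\nu)$ to $\rho$, until a primitive frame is
reached. The rank never increases.
The frame $\rho$ existed before the stage that created $(\rho,\nu)$.
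Hence the composite frames in this chain come from different stages,
and there are at most $Z^3$ of them.
Each contributes $|\lambda_\nu|\le Z$ to the length.
By Lemma \ref{lem:cappings} at most $m$ consecutive frames of the
chain are capped, and each contributes at most $K$.
Therefore the length is at most
\[
K+Z^3\cdot Z+(Z^3+1)mK\le4Z^5\le Z^7.
\]

$\bullet$ The composite frames created in one stage have different
lengths. So there are at most $Z^3\cdot Z^7$ composite frames of rank
at most $k$.
Every frame of rank at most $k$ arises from one of these, or from a
primitive frame, by at most $m$ cappings. The number of such frames is
therefore at most $(c+Z^{10})c^m\le Z^{12}=Z_k$.
\end{proof}

\begin{theorem}
\label{thm:exist}
There is a polynomial $\pi$ such that every pushdown realization $\cR$
has a certificate of size at most $2^{2^{2^{\pi(|\cR|)}}}$ with the
following property: if $B_1,B_2$ are stable modes and $B_1T=B_2T$ for
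all tails $T$, then $(B_1,B_2)$ is an equation at the root.
\end{theorem}
\begin{proof}
By (\ref{eq:rank}) and Lemma \ref{lem:count}, there are never more
than $Z_m$ frames, and their lengths are at most $Z_m$.
Hence there are at most $cZ_m$ nodes, and the construction of
Subsection \ref{subsec:constr} stops after at most $mcZ_m$ stages.
At that point there is no stuck item, so by Lemma \ref{lem:closed} we
have a certificate.

A node has at most $2Z_m$ sites. It therefore has at most
$m+2|Q|cZ_m$ positions with cap at most $K$, each with a stack of
length at most $K+2Z_m$.
So the size of the certificate is polynomial in $Z_m$, $|\Sigma|^M$
and $|\cR|$.
Since $m$, $M$ and $\log c$ are at most exponential in a polynomial of
$|\cR|$, the number $\log Z_m=m\cdot12^{m+1}\log c$ is at most doubly
exponential.

Finally, $B_1$ and $B_2$ are low with cap $1$ at the root. If they
agree on all tails, then $(B_1,B_2)$ belongs to (E1).
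\end{proof}

\section{Equivalence of Deterministic Pushdown Automata}
\label{sec:main}
We consider DPDA in the usual sense, with arbitrary deterministic
$\varepsilon$-moves and acceptance by final states. The passage to a
pushdown realization is the standard normalization of
$\varepsilon$-moves (cf. \cite{Sen,Jan12}), which we recall.

Take the disjoint union of the two automata. Add a bottom symbol that
is never erased, and for each automaton an initial stack symbol which
is replaced by its initial stack on top of the bottom symbol.
Add a rejecting sink to which all missing transitions lead.
Let the state also record, in one bit, whether a final state has been
visited since the last letter was read.

For every mode, follow the $\varepsilon$-moves. They erase the top
symbol, or go on forever, or stop at a mode that reads letters.
In the last case the top symbol has been replaced by a word of
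polynomial length, because no mode can recur without the stack having
dropped below it in between.
The case that occurs, and its result, are computed in polynomial time
by tabulating the results for all modes.
In the first case the mode is declared unstable.
In the other two cases it is declared stable, and its output is the
eventual value of the bit. Its rules lead to the sink in the second
case. In the third case they consist of the $\varepsilon$-moves
followed by one reading move.

In this way we obtain, in polynomial time, a pushdown realization
$\cR$ and two stable modes $B_1,B_2$ without exits. For every tail
$T$, the series $B_1T$ and $B_2T$ are the characteristic series of the
two languages.

\begin{theorem}
\label{thm:main}
Equivalence of deterministic pushdown automata is decidable in
nondeterministic triply exponential time, and hence in elementary
time.
\end{theorem}
\begin{proof}
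Construct $\cR$, $B_1$ and $B_2$ as above, and compute the words
$v(B,q)$ and the routes; this takes exponential time.
Guess data as in Definition \ref{def:cert}, of size at most the bound
in Theorem \ref{thm:exist}. Accept if (C1)--(C4) hold, the
substitutions have no cycles, and $(B_1,B_2)$ is an equation at the
root.
These conditions are purely combinatorial. They are checked in time
polynomial in the size of the data, in $m$ and in $|\Sigma|^M$.

If the automata are equivalent, some guess is accepted by Theorem
\ref{thm:exist}. If some guess is accepted, they are equivalent by
Proposition \ref{prop:sound}.
Trying all guesses gives a deterministic algorithm that runs in
quadruply exponential time.
\end{proof}

\begin{remark}
The number $M$ may be replaced throughout by any positive upper bound
for the lengths of the words $v(B,q)$.
If $\ell=2$ and these lengths are polynomial in $|\cR|$, then so are
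$m$ and $\log c$, and the certificates have doubly exponential size.
\end{remark}

\begin{remark}
Determinism enters through the expansions: a series determines the
relevant components of its tail by the shifts (\ref{eq:exit}), so
every condition in Section \ref{sec:exist} is a conjunction of
equations. This has no counterpart for bisimilarity, in accordance
with the lower bounds of \cite{BGKM,Jan14}.
We make no claim about general algebraic series, and we have no reason
to expect that the height of the tower in Theorem \ref{thm:main} is
optimal.
\end{remark}

\end{document}
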